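\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\GL}{GL}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
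\newcommand{\ee}{\mathsf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\oB}{\overline{\mathcal B}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}

\begin{document}

\title{Poisson summation on $L$-monoids: the geometric case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the unramified sheaf-theoretic form of the Braverman--Kazhdan Poisson summation conjecture, boundary terms included, for every reductive group $G$ and every $L$-monoid $X_\rho$. The boundary terms are the stalks of a complex on the stack of all maps from a curve to $G\backslash X_\rho/G$. This complex is characterized by a perversity estimate.
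\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$, with canonical bundle $\omega$. By sheaves we mean $\overline{\mathbb Q}_\ell$-sheaves or, when $k=\CC$, holonomic $D$-modules. The coefficient field is denoted by $\ee$.

Let $G$ be a connected reductive group with a character $\nu:G\to\GG_m$. Let $(\rho,V)$ be a representation of $G^\vee$ of dimension $r\ge1$ on which $\nu^\vee(z)$ acts by the scalar $z$. Let $X=X_\rho\supset G$ be the $L$-monoid of $\rho$ \cite[\S5]{Ngo}.

Over a global field $F$, Braverman and Kazhdan \cite[\S5]{BK} predicted local Schwartz spaces $\cS_\rho(G(F_v))$ and local Fourier transforms $\cF_\rho$. They also predicted an invariant functional $\Theta$ on the adelic Schwartz space such that
\begin{enumerate}
\item[(P1)] $\Theta(f)=\sum_{\gamma\in G(F)}f(\gamma)$ if $f$ is compactly supported in $G$ at one place;
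\item[(P2)] $\Theta(\cF_\rho f)=\Theta(f)$;
\item[(P3)] $\Theta$ is supported on $X(F)$.
\end{enumerate}
The non-Archimedean local theory is constructed by Hsu and Yao \cite{HY}, under assumptions on the local Langlands correspondence.

The global conjecture has two parts. When both $f$ and $\cF_\rho f$ are compactly supported at some place, it reflects the functional equations of the $L$-functions $L(s,\pi,\rho)$; see \cite{Laf}. For the remaining $f$, among them the basic function, one must first find the \emph{boundary terms}, that is, the contributions of the points of $X(F)-G(F)$. Geometric descriptions of boundary terms are known for matrices and for quadric cones; see \cite[\S10]{Mod}, \cite{Hsu} and the references there. For a general $L$-monoid, Bouthier, Ng\^o and Sakellaridis \cite{BNS} realized the basic function as the trace of a perverse sheaf. Their sheaf lives on the space of maps that land generically in $G$, so it does not see the boundary.

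In this paper we construct the boundary terms for all $(G,\rho)$ at the level of sheaves, and we prove the analogues of (P1)--(P3).

Put $\cY:=\Bun_G\times\Bun_G$. For a finite set $S\subset C(k)$, let $\cM_S$ be the ind-stack of triples $(E,E',\gamma)$, where $(E,E')\in\cY$ and $\gamma$ is a section over $C-S$ of the twist $X_{E,E'}$ of $X$. Thus $\cM_\emptyset=\mathrm{Maps}(C,G\backslash X/G)$. Let $\cM_S^\circ\subset\cM_S$ be the open locus where $\gamma$ lies generically in $G$, and let $\pi:\cM_S\to\cY$ be the projection. The functor $\pi_!$ plays the role of summation over $X(F)$.

The test objects are the perfect $(G^\vee)^S$-equivariant modules over
\[
\cA_S:=\bigotimes_{s\in S}\Sym\big(V_s^*\oplus V_s[-2]\big).
\]
They form a category $\cS_S$ with a Fourier transform $\cF_\rho$, which categorifies the spherical part of the Schwartz space (\S\ref{ssec:schwartz}). Each $M\in\cS_S$ gives a complex $\cB(M)$ on $\cM_S$ that vanishes outside $\cM_S^\circ$, and $\pi_!\cB(M)$ is the analogue of $\sum_{\gamma\in G(F)}f(\gamma)$. The module $M=\cA_S$ corresponds to the basic function. The terms \emph{compactly supported} and \emph{order} are explained in Definition \ref{def:order}; the module $\cA_S$ has order $\ge0$.

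\begin{theorem}\label{thm:A}
There are exact functors $\oB:\cS_S\to\Shv(\cM_S)$ and natural maps $\cB(M)\to\oB(M)$, compatible with enlarging $S$, with the following properties.
\begin{enumerate}
\item If $M$ is compactly supported, then $\cB(M)\to\oB(M)$ is an isomorphism.
\item If $M$ has order $\ge a$, then $\oB(M)$ lies in perverse degrees $\ge a$.
\end{enumerate}
These properties determine $\oB(M)$ up to isomorphism. Moreover:
\begin{enumerate}\setcounter{enumi}{2}
\item For every $M$, the map $\cB(M)\to\oB(M)$ is an isomorphism over $\cM_S^\circ$.
\item The functor $\oB$ commutes with the Hecke functors at the points of $S$.
\item The complex $\oB(M)$ has constructible perverse cohomology sheaves, and it is supported on sections whose poles are bounded by a fixed divisor supported on $S$.
\end{enumerate}
\end{theorem}

View $\delta:=\det\rho$ as a cocharacter of the center of $G$, and define
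\[
\iota:\cY\longrightarrow\cY,\qquad (E,E')\longmapsto(E'\otimes\omega^{-\delta},E).
\]

\begin{theorem}[Poisson summation]\label{thm:B}
Suppose that $k=\CC$, or that $k=\overline{\mathbb F}_p$ with $p$ large in terms of the root datum of $G$. Then for every $M\in\cS_S$,
\[
\pi_!\,\oB(M)\;\cong\;\iota^*\,\pi_!\,\oB(\cF_\rho M).
\]
\end{theorem}

Theorem \ref{thm:A}(1) is (P1), and Theorem \ref{thm:B} is (P2). Property (P3) is the fact that $\oB(M)$ is a complex on the space of sections of $X$.

For the basic object, write $\oB:=\oB(\cA_\emptyset)$. Taking stalks in Theorem \ref{thm:B} gives, for any two $G$-bundles,
\begin{equation}\label{eq:RR}
H_c^*\big(\Gamma(C,X_{E,E'}),\,\oB\big)\;\cong\;H_c^*\big(\Gamma(C,X_{E'\otimes\omega^{-\delta},E}),\,\oB\big).
\end{equation}
For $G=\GG_m$ and $X=\mathbb A^1$ the complex $\oB$ is constant, and \eqref{eq:RR} is the Riemann--Roch theorem (\S\ref{sec:examples}). In general, the boundary stalks of $\oB$ agree with local intersection cohomology in a range of degrees (Corollary \ref{cor:IC}).

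\begin{remark}
We do not prove the numerical conjecture over global fields. Our test objects are unramified. Also, a boundary stalk of $\oB$ can have cohomology in infinitely many degrees (\S\ref{sec:examples}), so a passage to traces of Frobenius would require a regularization, which we do not carry out. For $k=\overline{\mathbb F}_p$ we make no claim that the isomorphism in Theorem \ref{thm:B} respects Frobenius.
\end{remark}

Theorem \ref{thm:A} is proved in \S\ref{sec:boundary}, and uses no form of the Langlands correspondence. We approximate $M$ by objects that are compactly supported at an auxiliary point $y$. The approximations are supported on nondegenerate sections with poles of growing order at $y$. They converge in the perverse $t$-structure, and a comparison of two auxiliary points shows that the limit has no pole at $y$. The boundary terms appear only in the limit. A regularization of the sum over $G(F)$ at one unramified place was used for functions by L.~Lafforgue \cite{Laf}.

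Theorem \ref{thm:B} is proved in \S\ref{sec:FE}. We use the spectral action \cite{Ga} to express $\pi_!\oB$ through a completion of the $L$-sheaf of $V$ in the sense of \cite{BZSV}. The symmetry of this $L$-sheaf is a case of linear Koszul duality \cite{MR}, and its interpretation as a functional equation comes from \cite{BZSV,FW}. We include a direct proof of the form that we need.

\section{Preliminaries}\label{sec:prelim}

All categories are DG categories over $\ee$, and all tensor products are derived.

\subsection{Sheaves}
For a scheme $Z$ of finite type, $\Shv(Z)$ is the ind-completion of the constructible derived category. It is extended to stacks by taking limits over smooth charts, and to ind-stacks by taking colimits along closed embeddings. We always use the perverse $t$-structure. The subcategories $\Shv^{\ge a}$ are stable under limits, and their intersection is zero. By Artin's theorem \cite[\S4.1]{BBD}, $\phi_!$ preserves $\Shv^{\ge a}$ if $\phi$ is affine, and $\phi_!$ is $t$-exact if $\phi$ is affine and quasi-finite.

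Call a tower $(\cK^n)$ \emph{convergent} if, for some $c$, the fiber of $\cK^{n+1}\to\cK^n$ lies in $\Shv^{\ge n-c}$ for all $n$. Then the fiber of $\lim_m\cK^m\to\cK^n$ lies in $\Shv^{\ge n-c}$, and this property characterizes the limit. We will use two consequences.
\begin{enumerate}
\item[(L1)] One has ${}^pH^i(\lim_m\cK^m)={}^pH^i(\cK^n)$ for $i\le n-c-2$.
\item[(L2)] An exact functor that lowers perverse degrees by a bounded amount commutes with limits of convergent towers.
\end{enumerate}

\subsection{Mapping stacks}
Let $\sigma$ be the cone spanned by the weights of $V$. We use the following properties of $X$ \cite[\S5]{Ngo}. It is a closed submonoid of a matrix algebra. The character $\nu$ extends to $X$, and $G=\{\nu\ne0\}$. If $\lambda\in\sigma$ is a cocharacter, then $\lambda(t)\in X(k[[t]])$.

Measure poles by means of the matrix embedding. The sections with poles bounded by a given divisor form a closed substack of $\cM_S$ that is affine and of finite type over $\cY$. Hence $\pi_!$ preserves $\Shv^{\ge a}$. For $S\subset S'$ the map $\cM_S\to\cM_{S'}$ is a closed embedding, and we omit the direct image from the notation. The \emph{degree} of a point $(E,E',\gamma)$ is $\deg\nu(E')-\deg\nu(E)$. On $\cM_S^\circ$ it is the degree of the divisor of $\nu(\gamma)$.

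The map $\cM_S^\circ\to\Bun_G$, $(E,E',\gamma)\mapsto E$, is representable because $\gamma$ is generically an isomorphism. It is also separated. Indeed, given two lifts $\gamma_1,\gamma_2$ over a discrete valuation ring that agree on the generic fiber, the isomorphism $\gamma_2\gamma_1^{-1}$ is defined outside finitely many points of a regular surface. It extends because $G$ is affine.

\subsection{Hecke objects}\label{ssec:hecke}
We use the symmetric monoidal category $\Rep(G^\vee)_\Ran$ and its action $\star$ by Hecke functors \cite{Ga,AGKRRV1}. We need a variant with marked points. Let $\Rep^+\subset\Rep(G^\vee)$ be the tensor subcategory generated by the representations with weights in $\sigma$. Put
\[
\cR_S:=\operatorname*{colim}_{I\sqcup S\to J\sqcup S}\ (\Rep^+)^{\otimes I}\otimes\Rep(G^\vee)^{\otimes S}\otimes\Shv(C^J).
\]
The colimit is over the twisted arrow category of finite sets under $S$. As usual, the transition functors are tensor products of representations and direct images of sheaves. There are symmetric monoidal functors
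\[
\Rep(G^\vee)^{\otimes S}\longrightarrow\cR_S\longrightarrow\Rep(G^\vee)_\Ran.
\]
These categories are graded by the diagonal action of $\nu^\vee$. We call this grading the \emph{weight} and denote it by $\wt$, so that $\wt(V)=1$ and $\wt(V^*)=-1$.

The geometric Satake equivalence \cite{MV} attaches to a tuple of representations a sheaf on the Hecke stack over $C^J\times\Bun_G$. This sheaf is universally locally acyclic and fiberwise perverse. If the representations at the moving points belong to $\Rep^+$, its reduced support maps to $\cM_S^\circ$. Tensor it with the $*$-pullback of a sheaf on $C^J$, and take the $!$-direct image to $\cM_S$. By the compatibility of the Satake functors with fusion, this defines a continuous functor
\[
\Sat:\cR_S\longrightarrow\Shv(\cM_S).
\]
An object of weight $d$ is sent to the part of degree $d$, and there we include the shift $[d+\dim\Bun_G]$ in the definition of $\Sat$.

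Let $\boldsymbol\Delta\in\Shv(\cY)$ be the $!$-direct image of $\ee[\dim\Bun_G]$ under the diagonal, and let Hecke functors act on the second factor of $\cY$. By base change,
\begin{equation}\label{eq:kernel}
\pi_!\Sat(R)\cong R\star\boldsymbol\Delta\,[d]\qquad\text{for $R$ of weight }d.
\end{equation}
Let $\tau$ denote the twist by the Chevalley involution of $G^\vee$, and let $\sw$ exchange the factors of $\cY$. Inversion on the Hecke stack corresponds to $\tau$, so (cf.\ \cite{AGKRRV2})
\begin{equation}\label{eq:swap}
\tau(R)\star\boldsymbol\Delta\cong\sw^*(R\star\boldsymbol\Delta),
\end{equation}
functorially in $R\in\Rep(G^\vee)_\Ran$.

\subsection{Schwartz objects}\label{ssec:schwartz}
Let $P:=V\otimes\ee_C\in\cR_S$. The symmetric powers of $P$ act on $\Bun_G$ by averaging functors of the kind studied in \cite{FGV}. For $s\in C(k)$ we have the Gysin and restriction maps
\begin{equation}\label{eq:seq0}
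\ee_s[-2]\longrightarrow\ee_C\longrightarrow\ee_s.
\end{equation}
The composite admits a null-homotopy, unique up to homotopy, since $\mathrm{Ext}^2(\ee,\ee)=\mathrm{Ext}^1(\ee,\ee)=0$. Fix one for each $s$. With $V_S:=\bigoplus_{s\in S}V_s$, we obtain a sequence
\begin{equation}\label{eq:seq}
V_S[-2]\longrightarrow P\longrightarrow V_S
\end{equation}
in $\cR_S$, together with a null-homotopy of the composite.

The second map makes $\Sym P$ a comodule over $\Sym V_S$, and hence a module over
\[
A_S:=\Sym V_S^*.
\]
The first map makes $\Sym P$ a module over $\Sym(V_S[-2])$. Because of the null-homotopy, this is an action by comodule maps. So $\Sym P$ is a module over $\cA_S=A_S\otimes\Sym(V_S[-2])$. For $M\in\cS_S$ we put
\[
\cB(M):=\Sat\big(\Sym P\otimes_{\cA_S}M\big).
\]
For $S\subset S'$ we regard $M$ as an object of $\cS_{S'}$ by extension of scalars. This does not change $\cB(M)$.

Let $\sh$ be the shearing functor, which applies the shift $[2m]$ in weight $m$. It is symmetric monoidal. A choice of isomorphism $\tau(V)\cong V^*$ identifies $\tau\sh(V[-2])$ with $V^*$, and $\tau\sh(V^*)$ with $V[-2]$. We multiply the second identification by $-1$, and get $\tau\sh(\cA_S)\cong\cA_S$. The \emph{Fourier transform} is the autoequivalence
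\[
\cF_\rho:=\tau\circ\sh:\cS_S\longrightarrow\cS_S.
\]

Let $\fa_s$ be the ideal generated by $V_s^*$, in $A_S$ or in $\cA_S$.

\begin{definition}\label{def:order}
Let $a\in\mathbb Z$. Below, $W$ runs over the irreducible representations of $(G^\vee)^S$ and $j$ over the integers with $-\wt(W)-j\ge a$.
\begin{enumerate}
\item An object of $\cS_S$ has \textbf{order $\ge a$} if it is a finite extension of objects $W\otimes\cA_S[j]$.
\item It is \textbf{compactly supported of order $\ge a$} if it is a finite extension of objects $W\otimes(\cA_S/\fa_s)[j]$ with $s\in S$.
\end{enumerate}
In both cases we also allow direct summands. An object is \textbf{compactly supported} if (2) holds for some $a$.
\end{definition}

Every object of $\cS_S$ has order $\ge a$ for some $a$.

\begin{remark}
Over a finite field, $W\otimes\cA_{\{s\}}$ corresponds to the spherical function whose Satake transform is the character of $W$ times the local $L$-factor. These functions span the spherical part of the space $\cS_\rho$ of \cite{HY}, and $\tau\circ\sh$ expresses the local functional equation. By Lemma \ref{lem:koszul} below, $\cA_{\{s\}}/\fa_s$ corresponds to a multiple of a central translate of the characteristic function of the maximal compact subgroup.
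\end{remark}

For an equivariant $A_S$-module $L$, write $M\otimes L:=M\otimes_{A_S}L$.

\begin{lemma}\label{lem:order}
Let $M\in\cS_S$ have order $\ge a$, and let $L$ be a finitely generated equivariant $A_S$-module with weights $\le-b$. Then $M\otimes L$ has order $\ge a+b$. If $L$ is killed by a power of some $\fa_s$, then $M\otimes L$ is compactly supported of order $\ge a+b$.
\end{lemma}

\begin{proof}
The generators of $A_S$ have weight $-1$. So the $j$th term of the minimal equivariant free resolution of $L$ is generated in weights $\le-b-j$. The resolution is finite, and the first claim follows. For the second, filter $L$ by the submodules $\fa_s^iL$, and resolve the graded pieces in the same way over the polynomial ring $A_S/\fa_s$.
\end{proof}

Let $P_s$ be the fiber of $P\to V_s$. It is the tensor product of $V$ with the extension by zero of $\ee_{C-s}$.

\begin{lemma}\label{lem:koszul}
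One has $\Sym P\otimes_{\cA_S}(\cA_S/\fa_s)\cong\Sym P_s\otimes\det V_s^*[r]$.
\end{lemma}

\begin{proof}
Put $A=\Sym V_s^*$. The left side is $\Sym P\otimes_A\ee$. By the self-duality of the Koszul resolution it equals $\underline{\mathrm{Hom}}_A(\ee,\Sym P)\otimes\det V_s^*[r]$. Since $P_s\to V_s$ is null, there is a natural map
\[
\Sym P_s\longrightarrow\underline{\mathrm{Hom}}_A(\ee,\Sym P).
\]
The two-step filtration $P_s\to P$ induces a filtration on the target, which is finite in each weight. On the associated graded, $P$ is replaced by $P_s\oplus V_s$. There the map is an isomorphism, because $\underline{\mathrm{Hom}}_A(\ee,\Sym V_s)=\ee$.
\end{proof}

\section{Construction of the boundary terms}\label{sec:boundary}

\subsection{Perversity estimates}
The open embedding $\cM_S^\circ\to\cM_S$ is not affine, and extension by zero along it can lower perverse degrees by an unbounded amount. For compactly supported objects there is no such loss.

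\begin{proposition}\label{prop:perv}
Let $M\in\cS_S$.
\begin{enumerate}
\item If $M$ has order $\ge a$, then the restriction of $\cB(M)$ to $\cM_S^\circ$ lies in $\Shv^{\ge a}$.
\item If $M$ is compactly supported of order $\ge a$, then $\cB(M)\in\Shv(\cM_S)^{\ge a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $W=\boxtimes_sW_s$ be irreducible. Since $\Sym^mP$ is a summand of $P^{\otimes m}$, it suffices to show that $\Sat(P^{\otimes m}\otimes W)|_{\cM_S^\circ}$ is concentrated in perverse degree $-\wt(W)$.

Let $Z$ be the support of the Satake sheaf of $V^{\boxtimes m}\boxtimes W$. It is proper over $C^m\times\Bun_G$, and the Satake sheaf shifted by $[m+\dim\Bun_G]$ is perverse on $Z$. The map $q:Z\to\cM_S^\circ$ is proper, because $\cM_S^\circ$ is separated over $\Bun_G$. At a point of $Z$ over $(x_1,\dots,x_m)\in C^m$ one has
\begin{equation}\label{eq:div}
\operatorname{div}\nu(\gamma)=x_1+\dots+x_m+\sum_{s\in S}\wt(W_s)\,s.
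\end{equation}
So $\gamma$ determines the $x_i$ up to order. Thus $q$ is finite and $q_!$ is $t$-exact. The degree is $d=m+\wt(W)$, so the shift in the definition of $\Sat$ places the result in perverse degree $-\wt(W)$.

(2) Put $W':=W\otimes\det V_s^*$. By Lemma \ref{lem:koszul}, $\cB(W\otimes\cA_S/\fa_s)$ is in each degree a summand of some $\Sat(P_s^{\otimes m}\otimes W')[r]$. Take $Z$ and $q$ as above for $W'$. This complex is the direct image from the open subset $Z'\subset Z$ where all $x_i\ne s$.

Let $\mathcal U\subset\cM_S$ be the locus where $\nu(\gamma)$ has order exactly $\wt(W'_s)$ at $s$. Inside the closed locus where the order is at least $\wt(W'_s)$, it is defined by the nonvanishing of one section of a line bundle. So the embedding $\mathcal U\to\cM_S$ is affine. Since $G=\{\nu\ne0\}$, we have $\mathcal U\subset\cM_S^\circ$. By \eqref{eq:div}, $Z'=q^{-1}(\mathcal U)$. Therefore $Z'\to\cM_S$ is affine and quasi-finite. By Artin's theorem our complex is concentrated in perverse degree $-\wt(W')-r=-\wt(W)$.
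\end{proof}

\subsection{Completion at an auxiliary point}
Let $M\in\cS_S$ have order $\ge a$. For a point $y\notin S$ put
\[
\cK_y^n:=\cB\big(M\otimes A_{S\cup\{y\}}/\fa_y^n\big)\in\Shv(\cM_{S\cup\{y\}}).
\]
In each degree this is a constructible complex, and it receives a map from $\cB(M)$.

\begin{proposition}\label{prop:limit}
The tower $(\cK_y^n)$ is convergent. Its limit lies in $\Shv^{\ge a}$, is supported on $\cM_S$, and is independent of $y$, naturally in $M$.
\end{proposition}

\begin{proof}
The module $\fa_y^n/\fa_y^{n+1}$ has weights $\le-n$ and is killed by $\fa_y$. By Lemma \ref{lem:order} and Proposition \ref{prop:perv}(2), the fiber of $\cK_y^{n+1}\to\cK_y^n$ lies in $\Shv^{\ge a+n}$. So the tower converges, and its limit lies in $\Shv^{\ge a}$.

Let $y'\notin S$ be a second point, and work with $S'=S\cup\{y,y'\}$. Put
\[
\cK^n_{y,y'}:=\cB\big(M\otimes A_{S'}/(\fa_y^n+\fa_{y'}^n)\big).
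\]
The kernel of $A_{S'}/\fa_y^n\to A_{S'}/(\fa_y^n+\fa_{y'}^n)$ has weights $\le-n$ and is killed by $\fa_y^n$. The same holds with $y$ and $y'$ exchanged. Hence both maps in
\[
\cK_y^n\longrightarrow\cK^n_{y,y'}\longleftarrow\cK_{y'}^n
\]
have fibers in $\Shv^{\ge a+n}$. Passing to the limit, we get
\[
\lim_n\cK_y^n\;\cong\;\lim_n\cK_{y'}^n\qquad\text{in }\Shv(\cM_{S'}).
\]
By (L2), the left side is supported on $\cM_{S\cup\{y\}}$ and the right side on $\cM_{S\cup\{y'\}}$. The intersection of these two closed substacks is $\cM_S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Define
\[
\oB(M):=\lim_n\cK_y^n\in\Shv(\cM_S).
\]
This is an exact functor of $M$, and it receives a natural map from $\cB(M)$. It is compatible with enlarging $S$, since by Proposition \ref{prop:limit} we may take $y$ outside the larger set. Property (2) is part of that proposition.

The fiber of $\cB(M)\to\cK_y^n$ is $\cB(M\otimes\fa_y^n)$, and $M\otimes\fa_y^n$ has order $\ge a+n$. By Proposition \ref{prop:perv}(1), this fiber lies in $\Shv^{\ge a+n}$ over the open locus $\cM^\circ_{S\cup\{y\}}$. This proves (3).

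Suppose that $M$ is compactly supported of order $\ge a$. The minimal free resolution of $\fa_y^n$ shows that $M\otimes\fa_y^n$ is compactly supported of order $\ge a+n$. By Proposition \ref{prop:perv}(2), the same fiber now lies in $\Shv^{\ge a+n}$ everywhere. This proves (1).

For $W\in\Rep(G^\vee)^{\otimes S}$ finite-dimensional, the Hecke functor $W\star$ acts on $\Shv(\cM_{S\cup\{y\}})$ by modifying $E'$ at $S$. We normalize its shift so that $W\star\Sat(R)=\Sat(W\otimes R)$. It has bounded perverse amplitude, so (L2) gives $\oB(W\otimes M)\cong W\star\oB(M)$. This is (4).

Constructibility in (5) follows from (L1). The object $M$ is built from finitely many modules $W\otimes\cA_S$. So $\cK_y^n$ is built from complexes $\Sat(\Sym^mP\otimes W\otimes W_y)$ with the same $W$, where $W_y$ is a representation placed at $y$. Modifications of type $V$ are integral points of the monoid $X$ and do not increase the order of a pole. Hence the poles at $S$ are bounded independently of $m$ and $n$. This proves (5).

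Finally, let $\oB'$ be another system of functors satisfying (1) and (2). Then there are triangles
\[
\oB'(M\otimes\fa_y^n)\longrightarrow\oB'(M)\longrightarrow\cK_y^n
\]
whose first terms lie in $\Shv^{\ge a+n}$. So $\oB'(M)\cong\lim_n\cK_y^n$.\qed

\medskip
Now that the functor exists, the auxiliary point can be dropped. Put $\fa:=\sum_{s\in S}\fa_s$.

\begin{corollary}\label{cor:complete}
If $S\ne\emptyset$, then
\[
\pi_!\oB(M)\cong\lim_n\pi_!\cB(M\otimes A_S/\fa^n).
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:order}, $M\otimes A_S/\fa^n$ is compactly supported and $M\otimes\fa^n$ has order $\ge a+n$. By Theorem \ref{thm:A}(1) and (2), there are maps $\oB(M)\to\cB(M\otimes A_S/\fa^n)$ with fibers in $\Shv^{\ge a+n}$. The functor $\pi_!$ preserves this bound.
\end{proof}

Let $j:\cM_\emptyset^\circ\to\cM_\emptyset$ be the open embedding, and let $i$ be the embedding of its complement. The complex $\cB^\circ:=j^*\oB$ is the perverse sheaf of the basic function.

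\begin{corollary}\label{cor:IC}
Suppose that $\cM_\emptyset-\cM_\emptyset^\circ$ has dimension $\le m$ near a point $x$. Then the stalks of $\oB$ and of $j_{!*}\cB^\circ$ at $x$ have the same cohomology in degrees $\le-m-2$.
\end{corollary}

\begin{proof}
Both complexes lie in $\Shv^{\ge0}$, and $i^!$ is left $t$-exact. So the fibers of their maps to $j_*\cB^\circ$ lie in $\Shv^{\ge0}$ and are supported on the boundary. The stalks of these fibers at $x$ vanish in degrees $<-m$.
\end{proof}

\section{The functional equation}\label{sec:FE}

\subsection{Three-term complexes}
Let $Z$ be a derived stack over $\CC$. Consider a sequence of perfect complexes
\begin{equation}\label{eq:three}
E_2[-2]\longrightarrow\cP\longrightarrow E_0
\end{equation}
with a null-homotopy of the composite. Define $E_1$ by
\[
E_1[-1]:=\mathrm{cone}\big(E_2[-2]\to\mathrm{fib}(\cP\to E_0)\big),
\]
and assume that each $E_i$ is a vector bundle, of rank $r_i$. We work with graded objects of $\QCoh(Z)$, and place $\cP$ and the $E_i$ in weight $1$. Put
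\[
e:=r_1-r_0-r_2,\qquad\varepsilon:=\det E_0^*\otimes\det E_1\otimes\det E_2^*=(\det\cP)^{-1}.
\]
The line bundle $\varepsilon$ has weight $e$.

As in \S\ref{ssec:schwartz}, $\Sym\cP$ is a module over $\cA:=\Sym(E_0^*\oplus E_2[-2])$. Let $\fa$ and $\fu$ be the ideals generated by $E_0^*$ and by $E_2[-2]$. The dual of \eqref{eq:three} is
\[
E_0^*[-2]\longrightarrow\cP':=\cP^\vee[-2]\longrightarrow E_2^*.
\]
It makes $\Sym\cP'$ a module over $\Sym(E_0^*[-2]\oplus E_2)=\sh\cA$. Here we multiply the action of $E_0^*[-2]$ by $-1$, to match the sign in the definition of $\cF_\rho$.

\begin{lemma}\label{lem:linear}
Let $M$ be an $\cA$-module obtained by shifts, finite extensions and direct summands from modules $W\otimes\cA$, where $W$ is a vector bundle of a single weight. Then in each weight the towers
\[
\sh\big(\Sym\cP\otimes_\cA M\otimes_\cA\cA/\fa^n\big)\qquad\text{and}\qquad
\varepsilon[e]\otimes\Sym\cP'\otimes_{\sh\cA}\sh\big(M\otimes_\cA\cA/\fu^n\big)
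\]
are isomorphic as pro-objects.
\end{lemma}

\begin{proof}
To give \eqref{eq:three} is to give maps $d_0:E_0\to E_1$ and $d_1:E_1\to E_2$, with a null-homotopy $h$ of $d_1d_0$. So \eqref{eq:three} is pulled back from the quotient of the derived affine scheme $\{d_1d_0=0\}$ by $\GL_{r_0}\times\GL_{r_1}\times\GL_{r_2}$. We first work on this universal stack. There we can compute with equivariant dg modules over the Koszul algebra $(\cO,\partial)$ generated by the entries of $d_0,d_1,h$. The complex $\cP$ is $\cO\otimes(E_0\oplus E_1[-1]\oplus E_2[-2])$, with differential $\partial+d_0+d_1+h$.

Write $x,\xi,u$ for the generators of $\Sym\cP$ coming from $E_0,E_1[-1],E_2[-2]$. The algebra $A:=\Sym E_0^*$ acts by the derivations $a=\partial/\partial x$. The differential of $\Sym\cP$ is $\partial+Q$, where
\[
Q=d_0(\xi,a)+d_1(u,\partial/\partial\xi)+h(u,a).
\]
The variables $x$ do not occur in $Q$. So the same formula defines a differential on
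\[
\cD:=\cO\otimes A\otimes\Sym(E_1[-1])\otimes\Sym(E_2[-2]).
\]
This is a dg module over $\cA$, and $\Sym\cP=\cD\otimes_A\Sym E_0$. No resolution is needed in this tensor product, because $\cD$ is a complex of free modules over the polynomial ring $A$.

The $A$-module $\Sym E_0$ is $R\Gamma_\fa(A)\otimes\det E_0^*[r_0]$, where $R\Gamma_\fa$ denotes local cohomology. Since $R\Gamma_\fa(A)\otimes_AA/\fa^n=A/\fa^n$, we obtain an isomorphism of towers of $\cA$-modules
\begin{equation}\label{eq:D}
\Sym\cP\otimes_\cA\cA/\fa^n\cong(\cD/\fa^n\cD)\otimes\det E_0^*[r_0].
\end{equation}
Let $\cD'$ be the module attached in the same way to the dual sequence. Then
\begin{equation}\label{eq:D'}
\Sym\cP'\otimes_{\sh\cA}\sh(\cA/\fu^n)\cong(\cD'/\fu^n\cD')\otimes\det E_2[r_2].
\end{equation}

Consider the Fourier isomorphism between the Weyl--Clifford algebras of $\cP$ and of its dual. It exchanges multiplications with derivations, with a sign. Since $d_0+d_1+h$ is strictly triangular, no trace term appears, and $Q$ is carried to the corresponding element for $\cP'$. The operators $a$ become the negatives of the multiplications by $E_0^*$, and the operators $u$ become the derivations along $E_2^*$. On the odd variables, the Fourier isomorphism is implemented by $\bigwedge E_1\cong\bigwedge E_1^*\otimes\det E_1$. After shearing, $a,\xi,u$ have cohomological degrees $2,-1,0$. Therefore
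\begin{equation}\label{eq:DD'}
\sh\cD\cong\cD'\otimes\det E_1[r_1]
\end{equation}
as modules over $\sh\cA$. Put $\cK:=\cD\otimes\det E_0^*[r_0]$. As $\det E_0^*$ has weight $-r_0$, we have $\sh(\det E_0^*[r_0])=\det E_0^*[-r_0]$. So \eqref{eq:DD'} gives
\[
\sh\cK\cong\varepsilon[e]\otimes\cD'\otimes\det E_2[r_2].
\]

Pull these isomorphisms back to $Z$. By \eqref{eq:D} and \eqref{eq:D'}, the two towers in the statement are the shearings of $(\cK/\fa^n\cK)\otimes_\cA M$ and $(\cK/\fu^n\cK)\otimes_\cA M$. Both map to $(\cK/(\fa^n+\fu^n)\cK)\otimes_\cA M$. We claim that the fibers of these two maps are pro-zero in each weight. This property is stable under shifts, extensions, direct summands and tensoring with $W$, so we may take $M=\cA$.

A monomial of degrees $\alpha,\beta,\gamma$ in $a,\xi,u$ has weight $\beta+\gamma-\alpha$, where $0\le\beta\le r_1$. In a fixed weight, $|\gamma-\alpha|$ is therefore bounded. So the filtrations of $\cD$ by the subcomplexes $\fa^n\cD$ and $\fu^n\cD$ are cofinal in each weight. This proves the claim.
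\end{proof}

\subsection{Proof of Theorem \ref{thm:B} for $D$-modules}
Let $k=\CC$, and let $\LS$ be the derived stack of de Rham $G^\vee$-local systems on $C$. There is a symmetric monoidal functor
\[
\Loc:\Rep(G^\vee)_\Ran\longrightarrow\QCoh(\LS).
\]
It sends $W_s$ to the fiber at $s$ of the flat bundle associated with $W$, and it sends $P$ to the de Rham cohomology $\cP:=R\Gamma_{\mathrm{dR}}(C,V)$. By the generalized vanishing theorem \cite[\S4.5]{Ga}, the Hecke action on $D$-modules on $\Bun_G$ factors through $\Loc$. The category of $D$-modules on $\cY$ is the tensor square of that on $\Bun_G$, since the latter is compactly generated \cite{DG}. So the action on the second factor of $\cY$ also factors through $\Loc$.

We may enlarge $S$ so that it is nonempty. Applying $\Loc$ to \eqref{eq:seq} gives a sequence \eqref{eq:three} with $E_0=E_2=V_S$. At each geometric point of $\LS$, the restriction $H^0(C,V)\to V_S$ is injective. Dually, the Gysin map $V_S\to H^2(C,V)$ is surjective. So the perfect complex $E_1$ has fibers concentrated in degree $0$, and it is a vector bundle. We have $e=-\chi(\cP)=(2g-2)r$.

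The sequence \eqref{eq:seq0} is Verdier self-dual up to the shift by $2$, and its null-homotopy is unique up to homotopy. Hence Poincar\'e duality identifies the dual of our sequence with the image of \eqref{eq:seq} under $\Loc\circ\tau$.

For $N\in\cS_S$, let $R^n_d(N)\in\cR_S$ be the part of weight $d$ of $\Sym P\otimes_{\cA_S}(N\otimes A_S/\fa^n)$. The functor $\tau$ negates weights, and $\cF_\rho$ exchanges $\fu$ with $\fa$. So Lemma \ref{lem:linear} in weight $d$ is an isomorphism of pro-objects
\[
\Loc\big(R^n_d(M)\big)[2d]\;\cong\;\varepsilon[e]\otimes\Loc\big(\tau R^n_{e-d}(\cF_\rho M)\big).
\]
Let both sides act on $\boldsymbol\Delta$, and shift by $[-d]$. By \eqref{eq:kernel} and \eqref{eq:swap} we get an isomorphism of pro-objects
\[
\pi_!\Sat\big(R^n_d(M)\big)\;\cong\;\varepsilon\star\sw^*\pi_!\Sat\big(R^n_{e-d}(\cF_\rho M)\big).
\]

It remains to identify the action of $\varepsilon$. Let $\sum n_xx$ be the divisor of a rational $1$-form. The de Rham complex has terms $V$ and $V\otimes\omega$, so
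\[
\varepsilon\cong\det R\Gamma(C,V\otimes\omega)\otimes\det R\Gamma(C,V)^{-1}\cong\bigotimes_x(\det V_x)^{\otimes n_x},
\]
where $R\Gamma$ denotes coherent cohomology. The Hecke functor of $\det V_x$ is the direct image under $E'\mapsto E'\otimes\cO(x)^\delta$. Hence $\varepsilon$ acts by the direct image under $(E,E')\mapsto(E,E'\otimes\omega^\delta)$, and $\varepsilon\star\sw^*=\iota^*$. Now take the limit over $n$ in each degree $d$, and apply Corollary \ref{cor:complete} to $M$ and to $\cF_\rho M$.\qed

\subsection{Proof of Theorem \ref{thm:B} for $\ell$-adic sheaves}
Let first $k=\CC$, and fix an isomorphism $\overline{\mathbb Q}_\ell\cong\CC$. Regular holonomic $D$-modules and constructible $\ell$-adic complexes both embed fully faithfully and $t$-exactly into constructible complexes for the classical topology. These embeddings are compatible with $\Sat$ and $\pi_!$, and by (L2) with our limits. So the isomorphism just proved carries over.

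Let now $k=\overline{\mathbb F}_p$, and lift $C$, $S$ and $G$ to the Witt vectors $W(k)$. Gaitsgory and Raskin \cite{GR} prove that the $!$-direct image of the constant sheaf under the diagonal of $\Bun_G$ is universally locally acyclic over $W(k)$. We impose their standing assumptions on $p$, which hold when $p$ is large in terms of the root datum.

Hecke functors preserve universal local acyclicity. By \eqref{eq:kernel}, the tower $\pi_!\cB(M\otimes A_S/\fa^n)$ on the special fiber is therefore obtained by applying nearby cycles to the same tower on the geometric generic fiber. Nearby cycles are $t$-exact, so by (L2) the same holds for the limits. They also commute with $\iota^*$. An algebraic closure of the fraction field of $W(k)$ is isomorphic to $\CC$, so the theorem follows from the previous case.\qed

\section{Examples}\label{sec:examples}

We give two examples with $G=\GG_m$ and $X=\mathbb A^1$. A point of $\cM_\emptyset$ is a pair of line bundles together with a section of $L=E'\otimes E^{-1}$. In degree $d$, constant sheaves are understood to be shifted by $[d+g-1]$.

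\subsection{The standard representation}
Let $r=1$. Then $\cB(\cA_\emptyset)$ is the constant sheaf on the nonzero sections of $L$, extended by zero. The ideal $\fa_y^n$ is free of rank one, and $\cB(\fa_y^n)$ is the same sheaf for $L(ny)$. Hence
\[
\cK_y^n=\mathrm{cone}\big(\ee_{H^0(L(ny))}\longrightarrow\ee_{H^0(L)}\big).
\]
All stalks of $\cK_y^n$ along $\cM_\emptyset$ vanish. However, for large $n$ the first term is concentrated in perverse degree $n$. So the limit $\oB$ is the constant sheaf on all of $\cM_\emptyset$, zero section included. In particular, the limit defining $\oB$ cannot be computed on stalks.

The two sides of \eqref{eq:RR} are one-dimensional. Equating the degrees in which they lie gives
\[
h^0(L)-h^0(\omega\otimes L^{-1})=\deg L+1-g.
\]

\subsection{The divisor function}
Let $r=2$, $C=\mathbb P^1$ and $\deg L=-2$. The only section of $L$ is zero, so the stalk of $\oB$ at this section is the stalk of $\pi_!\oB$. By Lemma \ref{lem:koszul}, the stalk of the $n$th graded piece of the tower $\pi_!\cK_y^n$ is, up to a shift independent of $n$,
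\[
\Sym^nV^*\otimes\Sym^n(V[-2])\otimes R\Gamma_c(\GG_m,\ee).
\]
It has dimension $(n+1)^2$ in each of the degrees $2n+1$ and $2n+2$. So the limit has dimension at least $(n+1)^2-n^2$ in degree $2n+1$, for every $n$. Thus the boundary terms need not be bounded complexes, even for a torus.

\begin{thebibliography}{AGKRRV2}

\bibitem[AGKRRV1]{AGKRRV1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[AGKRRV2]{AGKRRV2} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{Duality for automorphic sheaves with nilpotent singular support}, arXiv:2012.07665.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, \emph{$\gamma$-functions of representations and lifting}, Geom. Funct. Anal. (2000), Special Volume, Part I, 237--278.

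\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o and Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. 138 (2016), 81--108.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015), 19--125.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002), 367--417.

\bibitem[FW]{FW} T.~Feng and J.~Wang, \emph{Geometric Langlands duality for periods}, arXiv:2402.00180.

\bibitem[Ga]{Ga} D.~Gaitsgory, \emph{Outline of the proof of the geometric Langlands conjecture for $\GL_2$}, Ast\'erisque 370 (2015), 1--112.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

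\bibitem[Hs]{Hsu} C.-H.~Hsu, \emph{Geometrization of summation formulae for quadrics}, arXiv:2606.01491.

\bibitem[HY]{HY} C.-H.~Hsu and H.~Yao, \emph{Schwartz spaces on $L$-monoids: non-Archimedean}, arXiv:2607.28507.

\bibitem[La]{Laf} L.~Lafforgue, \emph{Noyaux du transfert automorphe de Langlands et formules de Poisson non lin\'eaires}, Jpn. J. Math. 9 (2014), 1--68.

\bibitem[Mod]{Mod} J.~R.~Getz, A.~Guti\'errez Terradillos, F.~Hosseinijafari, B.~Hu, S.~Lee, A.~Slipper, M.-H.~Tom\'e, H.~Yao and A.~Zhao, \emph{Modulation groups}, arXiv:2510.23932.

\bibitem[MR]{MR} I.~Mirkovi\'c and S.~Riche, \emph{Linear Koszul duality}, Compos. Math. 146 (2010), 233--258.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007), 95--143.

\bibitem[Ng]{Ngo} B.~C.~Ng\^o, \emph{Hankel transform, Langlands functoriality and functional equation of automorphic $L$-functions}, Jpn. J. Math. 15 (2020), 121--167.

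\end{thebibliography}

\end{document}
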